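# Sheets of reductive Lie algebras in arbitrary characteristic: a proof of Spaltenstein's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over an algebraically closed field of any characteristic, and let $\mathfrak g=\operatorname{Lie}G$. We prove Spaltenstein's conjecture that every sheet of $\mathfrak g$ contains exactly one nilpotent orbit, and we prove the same for $\mathfrak g^*$. We extend the Borho and Premet–Stewart classification of the sheets of $\mathfrak g$ to all $G$ and all characteristics. We also determine the nilpotent orbit in each sheet by truncated induction of Springer representations. The proofs use no case analysis and no computer calculation.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p\ge 0$, and let $G$ be a connected reductive $k$-group. Fix a maximal torus $T$ and a Borel subgroup $B\supset T$. Let $\Phi\supset\Phi^+$ be the roots and positive roots, $W$ the Weyl group, and $\nu=|\Phi^+|$.

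For a finite-dimensional $G$-module $V$, put
$$V_{(m)}=\{x\in V:\dim Gx=m\},\qquad \mathcal N=\{x\in V:0\in\overline{Gx}\}.$$
The irreducible components of the sets $V_{(m)}$ are the *sheets* of $V$. The orbits in $\mathcal N$ are called *nilpotent*.

### 1.1. Previous results

In characteristic $0$, each sheet of $\mathfrak g$ contains a unique nilpotent orbit. The sheets correspond to conjugacy classes of pairs consisting of a Levi subgroup and a rigid nilpotent orbit in its Lie algebra (Borho–Kraft [BK], Borho [Bo]).

Premet and Stewart [PS, Theorem 2.8] proved these statements under the *standard hypotheses*: $p$ is good, the derived group is simply connected, and $\mathfrak g$ has a nondegenerate invariant symmetric form. Partly by computer, they showed for exceptional groups that the rigid orbits, and the distribution of nilpotent orbits among sheets, are independent of good characteristic [PS, Theorems 1.3 and 1.4].

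Spaltenstein [Sp1] conjectured in 1982 that each sheet of $\mathfrak g$ contains a unique nilpotent orbit in every characteristic. He proved this in good characteristic and for classical groups; see also [Sp2] for $F_4$ in characteristic $2$. The general case is recorded as open in [PS, §3.1].

The difficulty is that in bad characteristic the connected centraliser of a semisimple element of $\mathfrak g$ need not be a Levi subgroup, so parabolic induction is unavailable. The best general result I know is due to Summerfield [Su]. He develops the theory of decomposition classes in all characteristics and proves the conjecture for sheets of Levi type.

### 1.2. New results

Say that $V$ is *of adjoint type* if
$$V=V^T\oplus\bigoplus_{\alpha\in\Phi}V_\alpha,$$
where $V_\alpha$ is a $T$-stable line of weight $c_\alpha\alpha$ for some rational $c_\alpha>0$. Both $\mathfrak g$ and $\mathfrak g^*$ are of adjoint type. So is Kato's exotic module, whose sheets for $p\neq2$ are studied in [ACEST].

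**Theorem A.** *Let $V$ be of adjoint type.*

1. *Let $X\subseteq V$ be a closed irreducible $G$-stable cone, and let $m$ be the largest dimension of an orbit in $X$. Then $X\cap\mathcal N$ is the closure of a single orbit, of dimension $m$.*
2. *Every sheet of $V$ contains exactly one nilpotent orbit. So does every connected component of every $V_{(m)}$.*

*In particular, Spaltenstein's conjecture and its coadjoint analogue hold for all $G$ and $p$.*

Now let $V=\mathfrak g$. A *toral centraliser* is a subgroup $M=G_s^\circ$ with $s\in\mathfrak g$ semisimple. It is reductive of maximal rank. Put
$$\mathfrak z_M=\mathfrak g^M,\qquad \mathfrak z_M^{\rm reg}=\{s\in\mathfrak z_M:G_s^\circ=M\}.$$
A *datum* is a pair $(M,\mathcal O)$, where $M$ is a toral centraliser and $\mathcal O$ is a nilpotent $M$-orbit in $\operatorname{Lie}M$. Its *decomposition class* is
$$D_G(M,\mathcal O)=G\cdot(\mathfrak z_M^{\rm reg}+\mathcal O).$$
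By Theorem A, the set $\overline{D_G(M,\mathcal O)}\cap\mathcal N$ has a dense orbit, which we call $\operatorname{Ind}_M^G\mathcal O$.

Call a nilpotent orbit *isolated* if it is not induced in this sense from a proper toral centraliser. Under the standard hypotheses the toral centralisers are the Levi subgroups, and "isolated" means "rigid". Let $\Sigma(M,\mathcal O)$ be the union of the orbits of maximal dimension in $\overline{D_G(M,\mathcal O)}$.

**Theorem B.** *For all $G$ and $p$, the map $(M,\mathcal O)\mapsto\Sigma(M,\mathcal O)$ is a bijection from the conjugacy classes of data with $\mathcal O$ isolated in $\operatorname{Lie}M$ to the sheets of $\mathfrak g$. For every datum,*
$$\Sigma(M,\mathcal O)=\bigcup_{s\in\mathfrak z_M}G\cdot\big(s+\operatorname{Ind}_M^{G_s^\circ}\mathcal O\big).\tag{1}$$

Let $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and let $R=\operatorname{Sym}(X^*(T)\otimes\Lambda)$. In §4 we realise the Springer representation of a nilpotent orbit $\mathcal O$ as an irreducible $W$-submodule $E_G(\mathcal O)\subset R$. It determines $\mathcal O$.

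**Theorem C.** *Let $M\supseteq T$ be a toral centraliser with Weyl group $W_M$. Then $E_G(\operatorname{Ind}_M^G\mathcal O)$ is the $W$-submodule of $R$ generated by $E_M(\mathcal O)$. That is,*
$$E_G(\operatorname{Ind}_M^G\mathcal O)=j_{W_M}^W\,E_M(\mathcal O).$$
*The same formula holds for Lusztig–Spaltenstein induction from any Levi subgroup. Hence the two kinds of induction agree when both are defined.*

The new case of Theorem C is that of non-Levi $M$; the Levi case goes back to [LS].

Theorems B and C determine the isolated orbits, the sheets, and the distribution of nilpotent orbits among sheets from the Springer correspondence, in every characteristic. We do not tabulate the outcome. In §7 we deduce [PS, Theorems 1.3 and 1.4] without a computer.

### 1.3. Method

Theorem A comes from a connectedness theorem of projective geometry. That theorem forces $X\cap\mathcal N$ to be connected in codimension one. But the nilpotent orbits are finite in number and have even dimension, so distinct components cannot meet in codimension one.

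For $\mathfrak g$ and $\mathfrak g^*$, these two facts about nilpotent orbits are known through classification, originally with computer assistance [He, Sp2, HS, Xu]. In §2 we give a short uniform proof for all modules of adjoint type. I do not know of an earlier uniform proof.

## 2. Nilpotent orbits are finite in number and even-dimensional

In §§2–4, $V$ is of adjoint type. Put $V_0=V^T$ and $V_\pm=\bigoplus_{\alpha\in\pm\Phi^+}V_\alpha$. These are the zero, positive and negative weight parts of $V$ for a regular dominant cocharacter $\lambda$. Thus $V_+$ and $V_0\oplus V_+$ are $B$-stable, and $B$ acts trivially on their quotient. The Hilbert–Mumford criterion gives $\mathcal N=GV_+$.

We have
$$\mathcal N\cap(V_0\oplus V_\pm)=V_\pm.\tag{2}$$
Indeed, let $x\in\mathcal N\cap(t+V_+)$ with $t\in V_0$. By the Bruhat decomposition, $bx\in wV_+$ for some $b\in B$ and $w\in W$. Comparing $V_0$-components gives $t=0$. The other sign is symmetric.

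Let $\widetilde{\mathcal N}=G\times^BV_+$. It is smooth of dimension $2\nu$, and the map $\pi:\widetilde{\mathcal N}\to V$ is proper with image $\mathcal N$.

The $G$-orbit in $(G/B)^2$ indexed by $w$ has dimension $\nu+l(w)$. Over it, $\widetilde{\mathcal N}\times_V\widetilde{\mathcal N}$ is a vector bundle of rank $\dim(V_+\cap wV_+)=\nu-l(w)$. So this fibre product has exactly $|W|$ irreducible components, each of dimension $2\nu$.

Suppose that $Z\subseteq\mathcal N$ is locally closed and $G$-stable, and that all fibres of $\pi$ over $Z$ have dimension $\delta$. Then
$$\dim Z+2\delta\le2\nu,\qquad \dim Z+\delta=\nu+\dim(Z\cap V_+).\tag{3}$$
Stratifying by fibre dimension, we obtain for every closed $G$-stable $Z\subseteq \mathcal N$ that
$$\dim(Z\cap V_\pm)\le\tfrac12\dim Z.\tag{4}$$

We work in $D^b_c(V,\Lambda)$, ignore Tate twists, and write $\mathbb D$ for Verdier duality. Let $\mathcal P$ be the category of $G$-equivariant perverse sheaves supported on $\mathcal N$. Since $G$ is connected, $\mathcal P$ is a full subcategory of the perverse sheaves on $V$, closed under subquotients.

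By (3), $\pi$ is semismall. By the decomposition theorem [BBD],
$$\mathcal S=R\pi_*\Lambda[2\nu]$$
is therefore a semisimple self-dual object of $\mathcal P$.

The next lemma uses two ideas from Springer theory: exactness of parabolic restriction via hyperbolic localisation (see [AHR]), and the orthogonality of the Springer block to the other blocks (see [RR]). What matters here is that neither requires finiteness of the number of orbits.

**Lemma 2.1.** *If a simple object $F\in\mathcal P$ is not a summand of $\mathcal S$, then*
$$\operatorname{Hom}(F,\mathcal S[i])=0=\operatorname{Hom}(\mathcal S,F[i])\quad\text{for all }i\in\mathbb Z.$$

*Proof.* The support of $\mathcal H^jF$ is $G$-stable of dimension at most $-j$. By (4), $H^a_c(V_\pm,\mathcal H^jF)=0$ for $a>-j$. Hence $H^i_c(V_\pm,F)=0$ for $i>0$. The same holds for $\mathbb DF$.

Let $g_\pm:V_0\oplus V_\pm\to V$ be the inclusions and $q_\pm:V_0\oplus V_\pm\to V_0$ the projections. For a complex $F$ equivariant under $\lambda(\mathbb G_m)$, Braden's theorem [Br, Theorem 1] gives
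$$Rq_{+!}\,g_+^*F\cong Rq_{-*}\,g_-^!F.$$
By (2), both sides are supported at $0$, and the isomorphism reads
$$H^i_c(V_+,F)\cong H_c^{-i}(V_-,\mathbb DF)^\vee.$$
Thus $H^i_c(V_+,F)=0$ for all $i\ne0$. Put $A=H^0_c(V_+,F)$.

Let $q:\widetilde{\mathcal N}\to G/B$ be the projection. By equivariance, $R^iq_!\pi^*F$ is a local system with stalk $H^i_c(V_+,F)$. It is constant because $G/B$ is simply connected. Adjunction and Verdier duality on $\widetilde{\mathcal N}$ now give
$$\operatorname{Hom}(F,\mathcal S[i])\cong H_c^{2\nu-i}(\widetilde{\mathcal N},\pi^*F)^\vee\cong\big(H^{2\nu-i}(G/B)\otimes A\big)^\vee.$$
For $i=0$ the left side vanishes, because $\mathcal S$ is semisimple and $F$ is not a summand. Since $H^{2\nu}(G/B)\neq0$, we get $A=0$. So the left side vanishes for every $i$.

Applying this to $\mathbb DF$ proves the other vanishing. ∎

**Theorem 2.2.** *There are finitely many nilpotent orbits in $V$. For each such orbit $\mathcal O$, the complex $\mathrm{IC}(\overline{\mathcal O})$ is a summand of $\mathcal S$, and $\dim\mathcal O=2\dim(\mathcal O\cap V_+)$.*

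*Proof.* Let $\mathcal D'$ be the full triangulated subcategory of $D^b_c(V,\Lambda)$ generated by the simple summands of $\mathcal S$. Let $\mathcal D''$ be the one generated by the other simple objects of $\mathcal P$.

By Lemma 2.1 there are no nonzero morphisms between $\mathcal D'$ and $\mathcal D''$ in either direction. So the objects $K'\oplus K''$ with $K'\in\mathcal D'$ and $K''\in\mathcal D''$ are closed under shifts and cones. They therefore include every complex whose perverse cohomology sheaves lie in $\mathcal P$.

Let $\mathcal O$ be a nilpotent orbit, let $i:\overline{\mathcal O}\to V$ be the inclusion, and put $K=i_*i^*\mathcal S$. Its perverse cohomology sheaves lie in $\mathcal P$, so $K=K'\oplus K''$ as above. Since $K''$ is supported on $\overline{\mathcal O}$, adjunction gives
$$\operatorname{Hom}(K,K'')=\operatorname{Hom}(\mathcal S,K'')=0.$$
Hence $K''=0$. Every composition factor of every perverse cohomology sheaf of $K$ is thus a summand of $\mathcal S$.

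On the open subset $\mathcal O\subseteq\overline{\mathcal O}$, the cohomology sheaves of $K$ are local systems. The local system $\mathcal H^{-2\nu}K|_{\mathcal O}=(R^0\pi_*\Lambda)|_{\mathcal O}$ contains the constant sheaf, because the fibres of $\pi$ over $\mathcal O$ are nonempty. Therefore $\mathrm{IC}(\overline{\mathcal O})$ is one of those composition factors, and so it is a summand of $\mathcal S$. As $\mathcal S$ has finite length, there are finitely many nilpotent orbits.

Let $x\in\mathcal O$ and $\delta=\dim\pi^{-1}(x)$. The summand $\mathrm{IC}(\overline{\mathcal O})$ shows that $H^{2\nu-\dim\mathcal O}(\pi^{-1}(x))\ne0$. Hence $2\delta\ge2\nu-\dim\mathcal O$. So the inequality in (3) is an equality for $Z=\mathcal O$, and the second formula in (3) gives $\dim\mathcal O=2\dim(\mathcal O\cap V_+)$. ∎

The connected group $k^\times$ permutes the finitely many nilpotent orbits by scaling, so it preserves each of them.

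## 3. Proof of Theorem A

We use the following connectedness theorem, valid over any algebraically closed field [FH, Corollary 1].

> If $A,A'\subseteq\mathbb P^N$ are closed irreducible subvarieties with $\dim A+\dim A'>N$, then $A\cap A'$ is connected.

**Part (1).** Let $n=\dim X$. The ring $k[X]^G$ is a finitely generated graded domain. Choose a homogeneous system of parameters $f_1,\dots,f_c$ for it. Invariants separate disjoint closed $G$-stable subsets of $X$, so
$$X\cap\mathcal N=\{x\in X:f_1(x)=\dots=f_c(x)=0\}.$$

The map $(f_1,\dots,f_c):X\to\mathbb A^c$ is dominant and constant on orbits. The orbits of dimension $m$ fill a dense open subset of $X$. Hence $m\le n-c$.

By Krull's theorem, every component of $X\cap\mathcal N$ has dimension at least $n-c$. By Theorem 2.2 it is an orbit closure, so it has dimension at most $m$. Thus $m=n-c$, and every component is the closure of an orbit of dimension $m$.

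Suppose that there is more than one component. Let $Y_1$ be one of them, and let $Y_2$ be the union of the others. The cone $Y_1\cap Y_2$ contains $0$ and is a finite union of nilpotent orbits of dimension less than $m$. All nilpotent orbits have even dimension, so
$$0\le\dim(Y_1\cap Y_2)\le m-2.$$
Choose linear forms $l_1,\dots,l_{m-2}$ on $V$ whose common kernel $L$ meets $Y_1\cap Y_2$ only in $0$. Each cone $Y_i\cap L$ has dimension at least $2$.

The forms $f_i$ and $l_j$ number $c+m-2=n-2$ in total. Their common zero set in $\mathbb P(X)$ is the disjoint union
$$\mathbb P(Y_1\cap L)\ \sqcup\ \mathbb P(Y_2\cap L)$$
of two nonempty closed sets.

Raise the forms to powers of a common degree and apply the corresponding Veronese embedding. The zero set becomes the intersection of an irreducible projective variety of dimension $n-1$ with a linear subspace of codimension at most $n-2$. By the connectedness theorem it is connected. This contradiction proves (1).

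**Part (2).** Let $\Sigma\subseteq V_{(m)}$ be a sheet. It is stable under the connected group $G\times k^\times$. So $X=\overline\Sigma$ is an irreducible $G$-stable cone with largest orbit dimension $m$, and $\Sigma=X\cap V_{(m)}$. By (1), $\Sigma$ contains exactly one nilpotent orbit.

Suppose that two sheets meet at $x\in V_{(m)}$. By (1), the cone $\overline{k^\times Gx}$ contains a nilpotent orbit of dimension $m$. That orbit lies in both sheets. Hence all sheets in a connected component of $V_{(m)}$ contain the same nilpotent orbit. ∎

## 4. Springer representations and multidegrees

We need versions, in arbitrary characteristic, of constructions due to Borho–MacPherson [BM] and to Joseph and Hotta (see [BBM]). We include the proofs.

Identify $H^{2d}_G(\widetilde{\mathcal N})=H_T^{2d}(V_+)$ with the degree $d$ part $R^d$ of $R$. The algebra $\operatorname{End}(\mathcal S)$ acts on $H_G^{2d-2\nu}(V,\mathcal S)=R^d$.

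**Lemma 4.1.** *The action on $R$ identifies $\operatorname{End}(\mathcal S)$ with $\Lambda[W]$, acting on $R$ in the natural way.*

*Proof.* By base change and duality, $\operatorname{End}(\mathcal S)$ is the top Borel–Moore homology of $\widetilde{\mathcal N}\times_V\widetilde{\mathcal N}$ (as in [CG, §8.6]). So it has dimension $|W|$.

Let $\alpha$ be a simple root. The subspace $V^\alpha=\bigoplus_{\beta\in\Phi^+\setminus\{\alpha\}}V_\beta$ is the positive part of $V$ for a cocharacter defining the minimal parabolic $P_\alpha$. Hence it is $P_\alpha$-stable. Consider
$$\widetilde{\mathcal N}\xleftarrow{\ \iota\ }G\times^BV^\alpha\xrightarrow{\ r\ }G\times^{P_\alpha}V^\alpha.$$
All three varieties are smooth, and they are proper over $V$. The map $\iota$ is the inclusion of a divisor, and $r$ is a $\mathbb P^1$-bundle. The pullback and Gysin morphisms define an endomorphism $\iota_*r^*r_*\iota^*$ of $\mathcal S$.

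On $R$, the map $\iota^*$ is the identity. Up to sign, $r^*r_*$ is the divided difference $f\mapsto(f-s_\alpha f)/\alpha$, and $\iota_*$ is multiplication by $c_\alpha\alpha$. So this endomorphism acts as $\pm c_\alpha(1-s_\alpha)$.

The image of $\operatorname{End}(\mathcal S)$ in $\operatorname{End}(R)$ therefore contains the image of $\Lambda[W]$. The latter has dimension $|W|$, by linear independence of automorphisms. The lemma follows. ∎

Consequently
$$\mathcal S=\bigoplus_{E\in\operatorname{Irr}W}E\otimes F_E,$$
where the $F_E$ are pairwise non-isomorphic simple objects of $\mathcal P$. The $E$-isotypic part of $R^d$ is $E\otimes H_G^{2d-2\nu}(V,F_E)$.

Each $F_E$ has the form $\mathrm{IC}(\overline{\mathcal O},\mathcal L)$, with $\mathcal L$ an irreducible equivariant local system on a nilpotent orbit $\mathcal O$. Its equivariant cohomology vanishes below degree $-\dim\mathcal O$. In that degree it equals $H^0(\mathcal O,\mathcal L)$, which is one-dimensional if $\mathcal L$ is trivial and zero otherwise.

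Put $d(\mathcal O)=\nu-\frac12\dim\mathcal O$. By Theorem 2.2 there is a unique $E$ with $F_E=\mathrm{IC}(\overline{\mathcal O})$. By the preceding paragraph, $E$ occurs exactly once in $R^{d(\mathcal O)}$ and does not occur in lower degree. **We define $E_G(\mathcal O)\subseteq R^{d(\mathcal O)}$ to be this copy of $E$.**

Distinct orbits give non-isomorphic modules. The subspace $E_G(\mathcal O)$ does not depend on the choice of $B\supset T$, since it is $W$-stable and $W$ permutes these choices transitively.

Now let $Y\subseteq V_+$ be a nonempty closed $T$-stable subscheme of codimension $d$. Its *multidegree* $[Y]\in R^d$ is the $T$-equivariant class of its top-dimensional cycle. The weights of $V_+$ lie in an open half-space, so the following standard facts apply [MS, Chapter 8].

* **(M1)** $[Y]\ne0$.
* **(M2)** Both $d$ and $[Y]$ depend only on the quotient of formal characters $\operatorname{ch}k[Y]/\operatorname{ch}k[V_+]$.

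In a flat family of such subschemes over a principal ideal domain, the weight spaces of the coordinate ring are free of finite rank. So, by (M2), $d$ and $[Y]$ are constant in the family.

**Lemma 4.2.** *Let $\mathcal O$ be a nilpotent orbit. If $Y$ as above is supported in $\overline{\mathcal O}$ and $\dim Y=\frac12\dim\mathcal O$, then $[Y]$ generates the $W$-module $E_G(\mathcal O)$.*

*Proof.* By (4), the top-dimensional components of $Y$ are components of $\overline{\mathcal O}\cap V_+$. They are therefore $B$-stable. So $[Y]$ is the class of a $G$-stable cycle of codimension $d(\mathcal O)$ on $\widetilde{\mathcal N}$, supported in $\pi^{-1}(\overline{\mathcal O})$.

With $i:\overline{\mathcal O}\to V$ the inclusion, it follows that $[Y]$ lies in the image of
$$H_G^{-\dim\mathcal O}(\overline{\mathcal O},i^!\mathcal S)\longrightarrow H_G^{-\dim\mathcal O}(V,\mathcal S)=R^{d(\mathcal O)}.$$
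This map respects the decomposition of $\mathcal S$.

If $F_E$ is not supported in $\overline{\mathcal O}$, then $i^!F_E$ lies in perverse degrees $\ge1$. It then lies in ordinary degrees $\ge1-\dim\mathcal O$, and contributes nothing. If $F_E$ is supported in $\overline{\mathcal O}$, it contributes only when $F_E=\mathrm{IC}(\overline{\mathcal O})$, by the description of its cohomology above.

Thus $[Y]\in E_G(\mathcal O)$. It is nonzero by (M1), and $E_G(\mathcal O)$ is irreducible. ∎

## 5. Proof of Theorem C

From now on $V=\mathfrak g$, $\mathfrak t=\operatorname{Lie}T$ and $\mathfrak u=V_+$.

Every semisimple element is conjugate into $\mathfrak t$. For $s\in\mathfrak t$, the group $M=G_s^\circ$ is reductive, with Lie algebra $\mathfrak g_s$ and root system $\Phi_M=\{\alpha:d\alpha(s)=0\}$ [St, Lemma 3.7]. Hence
$$\mathfrak z_M=\{t\in\mathfrak t:d\alpha(t)=0\text{ for all }\alpha\in\Phi_M\},$$
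and $\mathfrak z_M^{\rm reg}$ is dense and open in this space.

By the Jordan decomposition, $x\in D_G(M,\mathcal O)$ if and only if the datum $(G_{x_s}^\circ,G_{x_s}^\circ x_n)$ is conjugate to $(M,\mathcal O)$. So the decomposition classes form a finite partition of $\mathfrak g$. Each is irreducible and stable under $G\times k^\times$.

All orbits in $D_G(M,\mathcal O)$ have dimension $\dim G-\dim M+\dim\mathcal O$. Theorem A thus shows that $\operatorname{Ind}_M^G\mathcal O$ is well defined and that
$$\dim\operatorname{Ind}_M^G\mathcal O=\dim G-\dim M+\dim\mathcal O.\tag{5}$$

**Toral centralisers.** Fix $s\in\mathfrak z_M^{\rm reg}$, and put $\mathfrak u_M=\mathfrak u\cap\operatorname{Lie}M$ and $D=D_G(M,\mathcal O)$. By Theorem 2.2 and (4), applied to $M$, the variety $\overline{\mathcal O}\cap\mathfrak u_M$ has a component $Y_M$ of dimension $\frac12\dim\mathcal O$. By Lemma 4.2, its multidegree $[Y_M]$, taken in $\mathfrak u_M$, generates $E_M(\mathcal O)$ as a $W_M$-module.

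Let $U'$ be the product, in a fixed order, of the root subgroups $U_\alpha$ with $\alpha\in\Phi^+\setminus\Phi_M$. Consider the $T$-equivariant morphism
$$\varphi:U'\times\mathfrak u_M\to\mathfrak u,\qquad(u,y)\mapsto u\cdot(s+y)-s.$$
Its differential at $(1,0)$ is bijective, because $d\alpha(s)\neq0$ for $\alpha\notin\Phi_M$. Source and target are affine spaces of the same dimension, on which $\lambda$ acts with positive weights. By the graded Nakayama lemma, $\varphi^*$ is surjective. So $\varphi$ is an isomorphism.

Put $Y=\varphi(U'\times Y_M)$. By (M2) and (5),
$$[Y]=[Y_M],\qquad\dim Y=\tfrac12\dim\operatorname{Ind}_M^G\mathcal O.$$
By construction, $s+Y\subseteq\overline D$.

Let $\mathcal Y\subseteq\mathbb A^1\times\mathfrak u$ be the closure of $\{(a,ay):a\in k^\times,\ y\in Y\}$. It is integral and $T$-stable, and it is flat over $\mathbb A^1$. Its fibre at $1$ is $Y$. So its fibre $Y_0$ at $0$ has the same dimension and multidegree as $Y$.

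Since $\overline D$ is a closed cone, $as+y\in\overline D$ for all $(a,y)\in\mathcal Y$. Hence $Y_0$ is supported in $\overline D\cap\mathcal N=\overline{\operatorname{Ind}_M^G\mathcal O}$. By Lemma 4.2, $[Y_0]=[Y_M]$ generates $E_G(\operatorname{Ind}_M^G\mathcal O)$ as a $W$-module. This proves the formula.

**Levi subgroups.** Now let $M$ be a Levi subgroup of a parabolic $P$. After conjugation we may assume that both are standard. Let $\mathfrak n$ be the Lie algebra of the unipotent radical of $P$.

The Lusztig–Spaltenstein induced orbit $\mathcal O'$ is the dense orbit of $G\cdot(\overline{\mathcal O}+\mathfrak n)$. This set is the image of $G\times^P(\overline{\mathcal O}+\mathfrak n)$, so $\dim\mathcal O'\le\dim\mathcal O+2\dim\mathfrak n$.

With $Y_M$ chosen as before, $Y_M+\mathfrak n\subseteq\overline{\mathcal O'}\cap\mathfrak u$. So (4) gives the reverse inequality. By Lemma 4.2, $[Y_M+\mathfrak n]=[Y_M]$ generates $E_G(\mathcal O')$. ∎

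## 6. Proof of Theorem B

**Proposition 6.1.** *For every datum $(M,\mathcal O)$,*
$$\overline{D_G(M,\mathcal O)}=\bigcup_{s\in\mathfrak z_M}G\cdot\Big(s+\overline{\operatorname{Ind}_M^{G_s^\circ}\mathcal O}\Big).$$

*Proof.* Write $D=D_G(M,\mathcal O)$. Let $s\in\mathfrak z_M$ and $H=G_s^\circ$. Then $M\subseteq H$, and $M$ is a toral centraliser of $H$. The set
$$\overline{D_H(M,\mathcal O)}=\overline{H\cdot(\mathfrak z_M+\mathcal O)}$$
lies in $\overline D$ and is stable under translation by $\pm s$. It contains $\overline{\operatorname{Ind}_M^H\mathcal O}$. This proves the inclusion $\supseteq$.

Conversely, let $x\in\overline D$ have Jordan decomposition $s+e$. Put $H=G_s^\circ$ and $\mathfrak h=\mathfrak g_s$. The set
$$\Omega=\{y\in\mathfrak h:\operatorname{ad}y\text{ is invertible on }\mathfrak g/\mathfrak h\}$$
is an open neighbourhood of $x$ in $\mathfrak h$.

The action map $\mu:G\times\Omega\to\mathfrak g$ is smooth, since $[\mathfrak g,y]+\mathfrak h=\mathfrak g$ for $y\in\Omega$. It is therefore open, and so $\mu^{-1}(\overline D)=\overline{\mu^{-1}(D)}$. As $\mu^{-1}(D)=G\times(D\cap\Omega)$, we get $x\in\overline{D\cap\Omega}$.

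For $y\in\Omega$, the operator $\operatorname{ad}y_s$ is also invertible on $\mathfrak g/\mathfrak h$. Thus $\mathfrak g_{y_s}\subseteq\mathfrak h$, and $G_{y_s}^\circ=H_{y_s}^\circ$. It follows that $D\cap\Omega$ is covered by finitely many classes $D_H(M',\mathcal O')$ with $(M',\mathcal O')$ conjugate to $(M,\mathcal O)$ under $G$.

The point $x$ lies in the closure of one of these classes. Since $M'\subseteq H$, we have $s\in\mathfrak z_{M'}$. Translating by $-s$ shows that the nilpotent element $e$ lies in $\overline{D_H(M',\mathcal O')}$. Hence $e\in\overline{\operatorname{Ind}_{M'}^H\mathcal O'}$. Conjugating $(M',\mathcal O')$ to $(M,\mathcal O)$ finishes the proof. ∎

*Proof of Theorem B.* Let $s\in\mathfrak z_M$, $H=G_s^\circ$ and $e\in\overline{\operatorname{Ind}_M^H\mathcal O}$. By (5),
$$\dim G(s+e)=\dim G-\dim H+\dim He\le\dim G-\dim M+\dim\mathcal O.$$
Equality holds exactly when $e\in\operatorname{Ind}_M^H\mathcal O$. So Proposition 6.1 implies (1).

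We claim that $\Sigma(M',\mathcal O')\subseteq\Sigma(M,\mathcal O)$ if and only if, after conjugating one of the data,
$$M\subseteq M'\quad\text{and}\quad\mathcal O'=\operatorname{Ind}_M^{M'}\mathcal O.\tag{6}$$
If the inclusion holds, then (6) follows by applying (1) to an element of $D_G(M',\mathcal O')$. If (6) holds, then $\mathfrak z_{M'}\subseteq\mathfrak z_M$, and (1) gives $D_G(M',\mathcal O')\subseteq\Sigma(M,\mathcal O)$. Taking closures in the relevant $\mathfrak g_{(m)}$ gives the inclusion.

Comparing $\dim M$ and $\dim M'$, we see that $\Sigma(M,\mathcal O)$ determines the datum up to conjugacy.

Each $\mathfrak g_{(m)}$ is a finite union of closed irreducible subsets of the form $\Sigma(M,\mathcal O)$. The sheets are the maximal ones. By the claim, $\Sigma(M',\mathcal O')$ is maximal exactly when $\mathcal O'$ is not induced from a toral centraliser of $G$ properly contained in $M'$.

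It remains to check that the toral centralisers of $G$ contained in $M'$ are exactly the toral centralisers of $M'$. If $G_s^\circ\subseteq M'$, then $s\in\operatorname{Lie}M'$ and $G_s^\circ=(M'_s)^\circ$. Conversely, let $M'=G_{s'}^\circ$ and $M=(M'_s)^\circ$, where we may assume $s,s'\in\mathfrak t$. Comparing root systems gives $M=G_{s+as'}^\circ$ for all but finitely many $a\in k$.

So $\Sigma(M',\mathcal O')$ is a sheet if and only if $\mathcal O'$ is isolated. ∎

## 7. Comparison with characteristic zero

Let $\Delta$ be the weighted Dynkin diagram of a nilpotent orbit for the complex group with the same root datum as $G$. Let $\lambda_\Delta$ be the corresponding dominant cocharacter, and let $\mathfrak g_{\ge2}$ be the sum of its weight spaces of weight at least $2$.

The set $G\cdot\mathfrak g_{\ge2}\subseteq\mathcal N$ is closed and irreducible. Denote its dense orbit by $\mathcal O_k(\Delta)$. In characteristic zero and in good characteristic, these are all the nilpotent orbits, with their usual labels [Pr].

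**Corollary 7.1.** *Let $p$ be arbitrary. Let $L$ be a standard Levi subgroup and $\Delta_L$ a weighted Dynkin diagram for $L$. Lusztig–Spaltenstein induction takes $\mathcal O_k(\Delta_L)$ to $\mathcal O_k(\Delta)$ if and only if it takes $\mathcal O_{\mathbb C}(\Delta_L)$ to $\mathcal O_{\mathbb C}(\Delta)$.*

*Proof.* By Theorem C, it suffices to show for every root datum that $E_G(\mathcal O_k(\Delta))$ is independent of $k$. In characteristic zero this follows from Lemma 4.2 by base change from $\overline{\mathbb Q}$. Assume $p>0$.

Use the split form of $G$ over $\mathbb Z$, and let $P$ be the parabolic defined by $\lambda_\Delta$. The image $\mathcal X$ of the proper morphism
$$G_{\mathbb Z}\times^{P_{\mathbb Z}}\mathfrak g_{\mathbb Z,\ge2}\to\mathfrak g_{\mathbb Z}$$
is closed and irreducible, and it surjects onto $\operatorname{Spec}\mathbb Z$. Its fibres therefore all have the same dimension. As sets, its geometric fibres are the closures $\overline{\mathcal O_K(\Delta)}$. So $\dim\mathcal O_K(\Delta)$ is independent of $K$.

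Over $\overline{\mathbb Q}$, choose a component $Y$ of $\overline{\mathcal O(\Delta)}\cap\mathfrak u$ of dimension $\frac12\dim\mathcal O(\Delta)$. It is defined over a number field. Take its closure over the localisation of the ring of integers at a prime above $p$.

This is a flat $T$-stable family whose special fibre, extended to $k$, is supported in $\overline{\mathcal O_k(\Delta)}$. By (M2) and Lemma 4.2, the same polynomial $[Y]$ generates the Springer representation in both characteristics. ∎

In good characteristic, it follows that an orbit is rigid exactly when the complex orbit with the same label is rigid. Under the standard hypotheses, Theorem B then shows that the sheets, and the nilpotent orbits they contain, match those over $\mathbb C$. This recovers [PS, Theorems 1.3 and 1.4].

## 8. Two examples

**"Isolated" cannot be replaced by "rigid" in Theorem B.** Let $G$ be of type $E_8$ and $p=2$. In Bourbaki's numbering, take $s\in\mathfrak t$ with $d\alpha_i(s)=\delta_{i8}$. Then $M=G_s^\circ$ has type $E_7A_1$ and dimension $136$.

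The orbit $\{0\}$ is isolated in $\operatorname{Lie}M$ by (5), so $\Sigma(M,\{0\})$ is a sheet. It contains $s$ and a unique nilpotent orbit, of dimension $112$. An orbit induced from a proper Levi subgroup has dimension at least $248-134=114$. So this nilpotent orbit is rigid, but it is not itself a sheet.

**Orbit dimension cannot be replaced by centraliser dimension in Theorem A.** Premet and Stewart [PS, §3.1] also raise the conjecture for *infinitesimal sheets*. These are the irreducible components of the sets on which $\dim\mathfrak g_x$ is constant. For them, uniqueness fails.

Let $p=2$ and $G=\mathrm{SO}_{2n}$ with $n\ge2$. Let $Q$ be the quadratic form, $\langle\,,\rangle$ its polarisation, and $v_{\pm1},\dots,v_{\pm n}$ a hyperbolic basis. Then $\mathfrak g=\bigwedge^2k^{2n}$, where $v\wedge w$ acts by $u\mapsto\langle v,u\rangle w+\langle w,u\rangle v$. Thus $\mathrm{Sp}_{2n}$ acts on $\mathfrak g$ by Lie algebra automorphisms.

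By Witt's theorem, the nilpotent elements
$$x_a=v_1\wedge(v_2+av_{-2}),\qquad a\in k,$$
are all conjugate under $\mathrm{Sp}_{2n}$. So their centralisers in $\mathfrak g$ have the same dimension. They form a line, and hence lie in one infinitesimal sheet.

However, $Q$ vanishes on the image of $x_0$ and not on the image of $x_1$. So $x_0$ and $x_1$ are not $G$-conjugate. Since $\bigwedge^2k^{2n}$ is self-dual, the same example works in $\mathfrak g^*$.
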